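\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{q}[prop]{Question}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\uR}{\underline R}
\newcommand{\uchi}{\underline\chi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ma}{Ma}
\DeclareMathOperator{\Ca}{Ca}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title{Calabi flow on K\"ahler threefolds:\\ smoothness at almost every time}
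\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a theorem of Chru\'sciel \cite{Chr}, the Calabi flow on a compact Riemann surface exists for all time and converges. Chen's proof \cite{Ch01} rests on two facts: several functionals decrease along the flow, and the flow shrinks distances in the space of K\"ahler potentials. The functional that keeps the area from concentrating is the Liouville energy. Chen asked for a counterpart of it in higher dimensions, and he later conjectured that the flow always exists for all time (see \cite{CH}).

Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n\ge2$. Write
\[
\omega_\varphi=\omega+\ddb\varphi,\qquad \mu_\varphi=\omega_\varphi^n\Big/\int_M\omega^n .
\]
Let $R_\varphi$ be the scalar curvature of $\omega_\varphi$ and $\uR$ its average. The Calabi flow is
\begin{equation}\label{flow}
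\partial_t\varphi=R_\varphi-\uR .
\end{equation}
The general continuation theorems in the literature are conditional. The flow continues while the Ricci curvature is bounded \cite{CH}, while $R$ is bounded \cite{CC}, or while $R$ is bounded in $L^p$ for some $p>n$ \cite{LZZ}. On surfaces it continues while the Sobolev constant is bounded \cite{LWZ}. The flow itself only bounds $R$ in $L^2$, which is a supercritical bound as soon as $n\ge3$. A finite-time singularity on $\mathbb{CP}^{10}$ has recently been announced \cite{OAI}.

One is therefore led to the \emph{weak Calabi flow} of Streets \cite{St1,St2} and Berman--Darvas--Lu \cite{BDL1}. It exists for all time and agrees with the smooth flow while the latter exists. However, it takes values in the completion $\cE^2$ of the space of K\"ahler potentials, whose elements need not even be bounded. The problem is to decide how much of it is a flow of K\"ahler metrics.

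\begin{defi}
A time $t>0$ is \emph{regular} for a weak Calabi flow $\varphi$ if there is an open interval $I\ni t$ such that $\varphi$ is smooth on $M\times I$, $\omega_\varphi>0$ there, and \eqref{flow} holds. The other times are \emph{singular}. They form a closed set $\Sigma\subset(0,\infty)$.
\end{defi}

Our main result says that on every K\"ahler threefold, in every K\"ahler class and for arbitrarily large data, the flow is smooth at almost all times.

\begin{theo}\label{main}
Let $n=3$. Let $\varphi_0$ be a smooth K\"ahler potential or, more generally, an element of $\cE^2$ such that $\mu_{\varphi_0}$ has an $L^q$ density for some $q>1$. Then the set $\Sigma$ of singular times of the weak Calabi flow starting at $\varphi_0$ has Hausdorff dimension at most $1/2$.

Moreover, this flow is the only continuous curve $[0,\infty)\to\cE^2$ starting at $\varphi_0$ which is locally Lipschitz for $t>0$ and is a smooth solution of \eqref{flow} on an open set of times of full measure.
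\end{theo}

This is the analogue of the theorem of Leray and Scheffer \cite{Le,Sc} on the three-dimensional Navier--Stokes equations, with the same exponent, and here with uniqueness. We do not decide whether $\Sigma$ can be nonempty when $n=3$.

The proof depends on an a priori estimate which holds in every dimension. Like the Liouville energy, it prevents the volume from concentrating.

\begin{theo}\label{apriori}
Let $n\ge2$ and $0<a<1/(n+1)$. There are $k,\Lambda>0$, depending only on $(M,\omega)$ and $a$, such that the functional
\begin{equation}\label{defN}
N(\varphi)=\int_M\Big(\frac{d\mu_\varphi}{d\mu_0}\Big)^{1+a}e^{-k\varphi}\,d\mu_0
\end{equation}
satisfies $N(\varphi(t))\le e^{\Lambda t}N(\varphi(0))$ for all $t\ge0$ along every weak Calabi flow.
\end{theo}

Here $\mu_0$ is the normalized volume form of $\omega$, and $N(\varphi)=+\infty$ if $\mu_\varphi$ is not absolutely continuous.

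\begin{cor}\label{geom}
Let $\varphi(t)$, $0\le t<T<\infty$, be a smooth Calabi flow in any dimension $n\ge2$. Then $\omega_{\varphi(t)}^n/\omega^n$ is bounded in $L^q$ for every $q<\frac{n+2}{n+1}$, and $\varphi(t)$ converges in a H\"older norm as $t\to T$. The metrics $\omega_{\varphi(t)}$ have uniformly bounded diameter, and there are $c,m>0$ such that all their balls of radius $r\le1$ have volume at least $cr^m$.
\end{cor}

Theorem \ref{main} follows from Theorem \ref{apriori} by interpolation. We compare the implicit Euler steps of lengths $\tau$ and $\tau/2$ issuing from $\varphi(t)$. The loss of Calabi energy on $[t,t+\tau]$ controls their discrepancy in $L^2$, and the bound on $N$ turns this into a bound in $L^\infty$. When $n=3$ and $t$ avoids a set of dimension at most $1/2$, the resulting $L^p$ bounds can be summed over dyadic $\tau$ for some $p>3$. The elliptic estimates of Chen--Cheng \cite{CC} and Li--Zhang--Zheng \cite{LZZ} then apply.

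Several ideas are borrowed. Estimating one convex functional along the minimizing movements of another is the flow interchange method of Matthes--McCann--Savar\'e \cite{MMS}. The convexity of $N$ is a relative of the convexity of the Mabuchi energy \cite{BB}, and we prove it with $\epsilon$-geodesics as in \cite{CLP}. Hisamoto \cite{Hi} recently approximated the Euler step by smooth potentials, using Leray--Schauder degree and a one-sided form of the Chen--Cheng $C^0$ estimate. Proposition \ref{euler} below is a variant of his construction.

\medskip
{\bf Organization:} Section 2 collects the results that we quote. In Section 3 we differentiate $N$ along the smooth flow and along geodesics. In Section 4 we pass to the weak flow and prove Theorem \ref{apriori} and Corollary \ref{geom}. Theorem \ref{main} is proved in Section 5. Section 6 lists some open questions.

\section{Summary of known results on K\"ahler potentials}

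Let $\cH$ be the space of smooth K\"ahler potentials. For $\varphi\in\cH$ we put
\[
F_\varphi=\log\frac{\omega_\varphi^n}{\omega^n},\qquad
\Delta_\varphi=\tr_\varphi\ddb,\qquad
R_\varphi=\tr_\varphi\Ric(\omega)-\Delta_\varphi F_\varphi ,
\]
and $\Ent(\varphi)=\int F_\varphi\,d\mu_\varphi$. For a closed real $(1,1)$-form $\chi$, let $\uchi$ be the average of $\tr_\varphi\chi$. The functionals $E$ and $J_\chi$ vanish at $0$ and have differentials
\[
dE(h)=\int h\,d\mu_\varphi,\qquad dJ_\chi(h)=\int h\,(\tr_\varphi\chi-\uchi)\,d\mu_\varphi .
\]
One has $\int\varphi\,d\mu_\varphi\le E(\varphi)\le\sup\varphi$ and $J_\omega\ge0$. The Mabuchi energy is $\Ma=\Ent-J_{\Ric(\omega)}$, and $d\Ma(h)=-\int h(R_\varphi-\uR)\,d\mu_\varphi$.

Let $(\cE^p,d_p)$ be the completion of $\cH$ for the Finsler norm $\|h\|_{L^p(\mu_\varphi)}$, and write $d=d_2$. If $u,w$ are bounded $\omega$-psh functions and $u_s$, $0\le s\le1$, is the weak geodesic from $u$ to $w$, its initial velocity is
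\[
v(u,w)=\inf_{0<s\le1}\frac{u_s-u}{s},\qquad\text{so that}\qquad \inf_M(w-u)\le v(u,w)\le w-u .
\]
By the maximum principle, $u_s$ depends continuously on its endpoints in the uniform norm.

\begin{known}[\cite{Ch00,Bl,Da1,Da2,DL}]\label{A}\
\begin{enumerate}
\item The space $(\cE^2,d)$ is CAT(0), and $|\sup u|\le C(1+d(0,u))$. Weak geodesics are constant speed geodesics for $d_p$, and
\begin{equation}\label{darvas}
C^{-1}d_p(u,w)^p\le\int|u-w|^p\,(d\mu_u+d\mu_w)\le C\,d_p(u,w)^p .
\end{equation}
\item If $u,w$ have bounded Laplacian, then
\[
\int v(u,w)\,d\mu_u=E(w)-E(u),\qquad \int|v(u,w)|^p\,d\mu_u=d_p(u,w)^p .
\]
\item For $0<\epsilon\le1$, any $u,w\in\cH$ are joined by a smooth path $\varphi_s\in\cH$ with $\ddot\varphi-|\partial\dot\varphi|_\varphi^2=\epsilon e^{-F_\varphi}$. The functions $\varphi$ and $\ddot\varphi$ are bounded independently of $\epsilon$, and $\varphi$ tends to the weak geodesic in $C^1(M\times[0,1])$ as $\epsilon\to0$.
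\item For $\psi,u,w\in\cH$,
\[
d(w,u)^2\ge d(\psi,u)^2-2\int v(\psi,u)\,v(\psi,w)\,d\mu_\psi .
\]
\end{enumerate}
\end{known}

The last item is the first variation formula for the distance combined with its convexity. A detailed proof is in \cite[Section 4.1]{Hi}.

\begin{known}[\cite{BB,BDL1,BDL2}]\label{B}
One has $|J_\chi(u)|\le C_\chi(1+d(0,u))$. The functional $\Ma$ extends to a convex lower semicontinuous functional on $\cE^2$, and every $u\in\cE^2$ is a $d$-limit of $u_j\in\cH$ with $\Ma(u_j)\to\Ma(u)$. If $\chi$ is a K\"ahler form or zero, and $\psi,w\in\cH$, then
\[
(\Ma+J_\chi)(w)\ge(\Ma+J_\chi)(\psi)-\int v(\psi,w)\big(R_\psi-\uR-\tr_\psi\chi+\uchi\big)\,d\mu_\psi .
\]
\end{known}

For $u\in\cE^2$ and $\tau>0$, the Euler step $P_\tau u$ is the unique minimizer on $\cE^2$ of $\Ma+d(u,\cdot)^2/2\tau$. When $\Ma(u)<\infty$, the Calabi energy of $u$ is defined as the squared slope
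\[
\Ca(u)=\Big(\sup_{w\ne u}\frac{(\Ma(u)-\Ma(w))_+}{d(u,w)}\Big)^2 .
\]

\begin{known}[\cite{May,AGS,St1,St2,BDL1}]\label{C}
The map $P_\tau$ is $1$-Lipschitz, and $P_\tau u\to u$ as $\tau\to0$. The weak Calabi flow $\varphi(t)=\lim_{m\to\infty}(P_{t/m})^m\varphi_0$ is a continuous semigroup of $1$-Lipschitz maps of $\cE^2$. Every smooth solution of \eqref{flow} is one of its trajectories. For $t>0$, the function $\Ca(t):=\Ca(\varphi(t))$ is finite and non-increasing, and
\[
\Ma(\varphi(t))-\Ma(\varphi(t+\tau))=\int_t^{t+\tau}\Ca(s)\,ds,\qquad
d(\varphi(t),\varphi(t+\tau))\le\int_t^{t+\tau}\Ca(s)^{1/2}\,ds .
\]
\end{known}

Recall that $\Capa(B)=\sup\mu_\xi(B)$, where $\xi$ runs over the $\omega$-psh functions with $-1\le\xi\le0$.

\begin{known}[Ko\l odziej; see \cite{GZ}]\label{D}
Suppose $u\in\cE^2$, $\sup u=0$ and $\mu_u=h\mu_0$, with $\|h\|_{L^q}\le A$ and $q>1$. Then a H\"older norm of $u$ is bounded in terms of $A$ and $q$, and $\mu_u\le C(A,q,m)\Capa^m$ for every $m>1$. In the uniform norm, $u$ depends continuously on $h\in L^q$.
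\end{known}

\begin{known}[{\cite{CC}, \cite[Theorem 1.1]{LZZ}}]\label{E}
Let $p>n$. Suppose $\varphi\in\cH$, $\sup\varphi=0$ and $\Delta_\varphi F_\varphi=-h+\tr_\varphi\eta$, where $h$ is a smooth function and $\eta$ is a smooth real $(1,1)$-form. If $\Ent(\varphi)$, $\max|\eta|_\omega$ and $\|h\|_{L^p(\mu_\varphi)}$ are at most $A$, then
\[
C^{-1}\omega\le\omega_\varphi\le C\omega,\qquad \|F_\varphi\|_{W^{2,p}}+\|\varphi\|_{C^{2,\kappa}}\le C,
\]
where $C$ and $\kappa\in(0,1)$ depend only on $\omega$, $p$ and $A$.
\end{known}

\begin{known}[\cite{He,HZ}]\label{F}
If $u\in C^{2,\kappa}$ and $\omega_u>0$, then \eqref{flow} has a smooth solution on some interval $(0,\epsilon)$ which converges uniformly to $u$ as $t\to0$.
\end{known}

We need two consequences of Ko\l odziej's method. We prove them because the exponent in the first one determines the number $1/2$ in Theorem \ref{main}.

\begin{lem}\label{cap}
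Let $u,w$ be bounded $\omega$-psh functions.
\begin{enumerate}
\item Suppose $|u|,|w|\le A$ and $\|d\mu_u/d\mu_0\|_{L^q}\le A$, with $q>1$. If $0<\alpha<\frac2{n+2}$, then $\sup(w-u)\le C(A,q,\alpha)\,d(u,w)^\alpha$.
\item Suppose $\sup u=\sup w=0$ and $\mu_u\le\delta^n\mu_w+A\mu_0$, with $0<\delta\le\frac12$. Then $u\ge\delta w-C(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\ge0$ be a non-increasing function such that, for some $B$ and some $m>1$,
\begin{equation}\label{dg}
V(s+Bt)\le B\,t^{-nm}V(s)^m\qquad(s\ge0,\ 0<t\le\tfrac12).
\end{equation}
If $V(s_0)$ is small enough in terms of $B,m,n$, then $V$ vanishes beyond $s_0+CV(s_0)^{(m-1)/nm}$. To see this, take steps $t_j$ with $t_j^{nm}=2B(2^{-j}V(s_0))^{m-1}$. Each of them halves the bound on $V$.

(1) Put $V(s)=\mu_u\{u<w-s\}$. Let $\xi$ be $\omega$-psh with $-1\le\xi\le0$. The comparison principle for $u$ and $(1-t)w+t\xi+t\inf w-s$ gives
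\[
t^n\Capa\{u<w-s-(1+2A)t\}\le V(s).
\]
By Theorem \ref{D}, \eqref{dg} holds for every $m>1$. We may assume that $d=d(u,w)$ is small. For $s_0=d^\alpha$, \eqref{darvas} gives $V(s_0)\le Cd^{2-2\alpha}$. Since $2-2\alpha>n\alpha$, we can take $m$ so large that $V(s_0)^{(m-1)/nm}\le Cd^\alpha$. Then $\{u<w-Cd^\alpha\}$ has zero capacity, so it is empty.

(2) Put $V(s)=\mu_0\{u<\delta w-s\}$. The Monge--Amp\`ere measure of $\delta w+t\xi-s$ is at least $\delta^n\mu_w+t^n\mu_\xi$. The comparison principle therefore gives $t^n\Capa\{u<\delta w-s-t\}\le AV(s)$, and \eqref{dg} holds with $m=2$. Finally, $V(s)\le\mu_0\{u<-s\}\le C/s$.
\end{proof}

By the H\"ormander--Tian inequality we may fix $\epsilon_0\in(0,\frac12]$ such that
\begin{equation}\label{alpha}
\int e^{2\epsilon_0(\sup w-w)}\,d\mu_0\le C\qquad\text{for all $\omega$-psh $w$}.
\end{equation}
The next lemma is the one-sided part of the $C^0$ estimate in \cite{CC}; see also \cite{Hi}. The proof follows the approach of \cite{DD}.

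\begin{lem}\label{oneside}
If $\psi\in\cH$, $\Ent(\psi)\le A$ and $\Delta_\psi F_\psi\ge-A-A\tr_\psi\omega$, then $\osc\psi\le C(A)$.
\end{lem}

\begin{proof}
Assume $\sup\psi=0$ and write $F=F_\psi$. The number $b=\int\sqrt{1+F^2}\,d\mu_\psi$ lies in $[1,A+2]$. By Yau's theorem there is $w\in\cH$ with $\sup w=0$ and $\mu_w=b^{-1}\sqrt{1+F^2}\,\mu_\psi$. Put $W=F+\epsilon_0w-(A+1)\psi$. The arithmetic-geometric mean inequality gives
\[
\Delta_\psi W\ge-A-(A+1)n+\epsilon_0n\big(b^{-1}\sqrt{1+F^2}\big)^{1/n},
\]
so $F\le C$ at a maximum point of $W$.

Let $\delta=\epsilon_0/(A+1)$. Where $\sqrt{1+F^2}\ge b\delta^{-n}$ we have $\mu_\psi\le\delta^n\mu_w$, and elsewhere $\mu_\psi\le C\mu_0$. Lemma \ref{cap}(2) gives $\epsilon_0w-(A+1)\psi\le C$. Hence $W\le C$, and so $F\le C-\epsilon_0w$. By \eqref{alpha}, $e^F$ is bounded in $L^2$, and Theorem \ref{D} applies.
\end{proof}

\section{A functional that controls the volume form}

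\subsection{Notations}

Fix $0<a<1/(n+1)$. Choose $k>0$ so large that
\[
\beta=k\omega+a\Ric(\omega)
\]
is a K\"ahler form with bisectional curvature at most $1$. This is possible because $\beta/k\to\omega$ smoothly. Define $N$ by \eqref{defN}, and let
\[
\cB_A=\{u\in\cE^2:\ d(0,u)\le A,\ N(u)\le A\}.
\]

\begin{lem}\label{basic}\
\begin{enumerate}
\item On $\cB_A$ the densities $d\mu_u/d\mu_0$ are bounded in $L^{1+a}$, and the potentials are bounded in a H\"older norm.
\item If $u,w\in\cB_A$ and $0<\alpha<\frac2{n+2}$, then $\|u-w\|_{L^\infty}\le C(A,\alpha)\,d(u,w)^\alpha$.
\item $N$ is lower semicontinuous on $\cE^2$.
\item If $N(u)<\infty$, there are $u_j\in\cH$ with $u_j\to u$ uniformly and $N(u_j)\to N(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|\sup u|$ is bounded on $\cB_A$, (1) follows from the definition of $N$ and Theorem \ref{D}. Then (2) is Lemma \ref{cap}(1). If $u_j\to u$ in $\cE^2$ with $N(u_j)$ bounded, the convergence is uniform by (2). The densities then converge weakly in $L^{1+a}$ to the density of $\mu_u$, which gives (3). For (4), approximate the density in $L^{1+a}$ by smooth positive probability densities, and use Yau's theorem and Theorem \ref{D}.
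\end{proof}

For the rest of this section $\varphi$ is smooth, and
\[
f=aF_\varphi-k\varphi,\qquad\rho=e^f .
\]
Integrals are taken against $\mu_\varphi$. Traces, norms and covariant derivatives refer to the metric $g$ of $\omega_\varphi$, and $\Ric$ and $R$ are its curvatures. In a unitary frame $\Delta h=h_{i\bar i}$ and $|\partial h|^2=h_ih_{\bar i}$. Thus $N(\varphi)=\int\rho$ and
\begin{equation}\label{dN}
dN_\varphi(h)=\int\rho\,\big((1+a)\Delta h-kh\big)=\int h\,\big((1+a)\Delta\rho-k\rho\big).
\end{equation}

\subsection{The derivative along the Calabi flow}

\begin{prop}\label{key}
There is $\Lambda>0$, depending only on $n,a,k$ and $\uR$, such that
\[
dN_\varphi(R_\varphi-\uR)\le\Lambda N(\varphi)\qquad\text{for all }\varphi\in\cH .
\]
\end{prop}

\begin{proof}
We integrate two squares by parts and add the results. Put $H=\ddb f$. We have $\rho_{j\bar i}=\rho(f_{j\bar i}+f_jf_{\bar i})$, and a closed real $(1,1)$-form $\xi$ satisfies $\nabla_j\xi_{i\bar j}=(\tr\xi)_i$. Hence, for such $\xi$ and any function $h$,
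\begin{equation}\label{parts}
\int\rho\,h|\partial f|^2=\int\rho\,(\Delta h-h\Delta f),\qquad
\int\rho\,\xi_{i\bar j}f_jf_{\bar i}=\int\rho\,\big(\Delta\tr\xi-\langle\xi,H\rangle\big).
\end{equation}

\emph{The first square.} Let $U_{ij}=\rho_{ij}/\rho=f_{ij}+f_if_j$. Commuting derivatives,
\[
\nabla_{\bar j}U_{ij}=(\Delta f)_i+(\Ric+H)_{i\bar j}f_j+f_i\Delta f .
\]
Therefore
\[
\int\rho|U|^2=\int U_{ij}\rho_{\bar i\bar j}
=\int\rho\,\Delta^2f-\int\rho\,(\Ric+H)_{i\bar j}f_jf_{\bar i}-\int\rho\,\Delta f\,|\partial f|^2 ,
\]
and \eqref{parts} gives
\begin{equation}\label{sq1}
\int\rho|U|^2=\int\rho\,\Big(-\Delta^2f-\Delta R+\langle\Ric,H\rangle+|H|^2+(\Delta f)^2\Big).
\end{equation}

\emph{The second square.} Let $b=\tr\beta$. Let $Q=\sum_{i,j}R^\beta_{i\bar ij\bar j}$, where the curvature tensor of $\beta$ is evaluated on a $g$-unitary frame. The choice of $k$ gives $Q\le b^2$. For a tensor $Z_{ij\bar q}$ write $|Z|_*^2=\sum_{i,j}\beta^{p\bar q}Z_{ij\bar q}\overline{Z_{ij\bar p}}$. The Chern--Lu formula \cite{Lu} for the identity map $(M,g)\to(M,\beta)$ reads
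\[
\Delta b=|\nabla_j\beta_{i\bar q}|_*^2+\langle\Ric,\beta\rangle-Q .
\]
Take $Z_{ij\bar q}=\nabla_j\beta_{i\bar q}+f_i\beta_{j\bar q}+f_j\beta_{i\bar q}$. Since $\beta$ is closed,
\[
|Z|_*^2=|\nabla_j\beta_{i\bar q}|_*^2+4\operatorname{Re}(b_if_{\bar i})+2b|\partial f|^2+2\beta_{i\bar j}f_jf_{\bar i}.
\]
Now $\int\rho\,b_if_{\bar i}=-\int\rho\,\Delta b$. Together with \eqref{parts} this gives
\begin{equation}\label{sq2}
\int\rho|Z|_*^2=\int\rho\,\Big(\Delta b-\langle\Ric,\beta\rangle+Q-2b\Delta f-2\langle\beta,H\rangle\Big).
\end{equation}

\emph{The sum.} In terms of $\theta=\beta-H$, the sum of \eqref{sq1} and \eqref{sq2} is
\begin{equation}\label{sum}
\int\rho\,\Big(|U|^2+|Z|_*^2+b^2+|\beta|^2-Q\Big)
=\int\rho\,\Big(\Delta(\tr\theta-R)+(\tr\theta)^2+|\theta|^2-\langle\Ric,\theta\rangle\Big).
\end{equation}
The left side is nonnegative. On the right side the background metric drops out of the bracket, because the definitions of $f$ and $\beta$ give
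\[
\theta=a\Ric+k\omega_\varphi,\qquad\tr\theta=aR+nk .
\]
We obtain
\[
(1-a)\int\rho\,\Delta R\le\int\rho\,\Big(a^2R^2-a(1-a)|\Ric|^2+\big(2a(n+1)-1\big)kR+n(n+1)k^2\Big).
\]
Since $|\Ric|^2\ge R^2/n$, the first two terms add up to at most $-c_0R^2$, where
\[
c_0=\frac an\big(1-(n+1)a\big)>0 .
\]
By \eqref{dN} we conclude that
\[
dN_\varphi(R-\uR)\le\int\rho\,\Big(-\frac{1+a}{1-a}\,c_0R^2+C|R|+C\Big)\le\Lambda\int\rho .\qedhere
\]
\end{proof}

This already proves Theorem \ref{apriori} up to the first singular time. To go past that time we need convexity.

\subsection{Convexity}

\begin{prop}\label{convex}
For $u,w\in\cH$ we have $N(w)\ge N(u)+dN_u(v(u,w))$, where $dN_u$ is given by the last expression in \eqref{dN}. For $u,w\in\cE^2$ with midpoint $m$ we have $N(m)\le\frac12(N(u)+N(w))$.
\end{prop}

\begin{proof}
Let $\varphi_s$ be any smooth path in $\cH$. In local holomorphic coordinates put
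\[
c=\ddot\varphi-|\partial\dot\varphi|^2,\qquad V^i=g^{i\bar j}\dot\varphi_{\bar j},\qquad
D=\partial_s-V^i\partial_i,\qquad\bar D=\partial_s-\bar V^j\partial_{\bar j}.
\]
For any complex function $h$ on $M\times[0,1]$ we have $\frac d{ds}\int h=\int Dh=\int\bar Dh$. Hence
\[
\frac{d^2N}{ds^2}=\int D\bar D\rho=\int\rho\,\big(|Df|^2+D\bar Df\big).
\]
Locally $f=aG-kY+y$, where $G=\log\det g$, the function $Y$ is a potential of $\omega_\varphi$ with $\dot Y=\dot\varphi$, and $y$ is a potential of $\beta$ independent of $s$. Write $c^{\bar j}=g^{i\bar j}c_i$. Direct differentiation gives
\[
D\dot\varphi=c,\qquad D\bar V^j=c^{\bar j},\qquad DY_{\bar j}=0,\qquad\bar DG=\partial_{\bar j}\bar V^j .
\]
It follows that
\begin{align*}
D\bar Dy&=\beta_{i\bar j}V^i\bar V^j-c^{\bar j}y_{\bar j},\\
D\bar DY&=c-c^{\bar j}Y_{\bar j},\\
D\bar DG&=\partial_{\bar j}V^i\,\partial_i\bar V^j+\partial_{\bar j}c^{\bar j}=|\bar\partial V|^2+\Delta c-c^{\bar j}G_{\bar j}.
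\end{align*}
Since $-\int\rho\,c^{\bar j}f_{\bar j}=\int\rho\,\Delta c$, we find
\begin{equation}\label{hess}
\frac{d^2N}{ds^2}=\int\rho\,\Big(|Df|^2+a|\bar\partial V|^2+\beta_{i\bar j}V^i\bar V^j\Big)+\int\rho\,\big((1+a)\Delta c-kc\big).
\end{equation}

Now take the path of Theorem \ref{A}(3), for which $c=\epsilon e^{-F}$. Then
\[
\int\rho\,\Delta c=\int\rho c\,\big(a|\partial F|^2-k\operatorname{Re}(F_j\varphi_{\bar j})\big)\ge-\frac{k^2}{4a}\int\rho c\,|\partial\varphi|^2 .
\]
As $0<c\le\ddot\varphi\le C$, we have $\rho c=e^{-k\varphi}\epsilon^ac^{1-a}\le C\epsilon^a$. Also $\int|\partial\varphi|^2=\int\varphi\,(\tr\omega-n)\le2n\sup|\varphi|$. So \eqref{hess} gives $d^2N/ds^2\ge-C\epsilon^a$.

Letting $\epsilon\to0$ proves the first assertion. With Lemma \ref{basic}(3) it also proves the second one for $u,w\in\cH$. The general case follows from Lemma \ref{basic}(3) and (4), since midpoints depend continuously on the endpoints.
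\end{proof}

\section{The estimate along the weak flow}

We first show that the Euler step from a smooth potential solves its Euler--Lagrange equation.

\begin{lem}\label{velocity}
Let $w\in\cH$, and let $\psi_j\to\psi$ in $C^2$, with $\omega_\psi>0$. Then $v(\psi_j,w)\to v(\psi,w)$ in $L^q$ for every $q<\infty$.
\end{lem}

\begin{proof}
Write $v_j$ and $v$ for these functions. They are uniformly bounded. The geodesics converge uniformly and $v$ is an infimum of difference quotients, so $\limsup v_j\le v$ pointwise. On the other hand $\int(v_j-v)\,d\mu_\psi\to0$ by Theorem \ref{A}(2). Thus $v_j\to v$ in $L^1$, and hence in $L^q$.
\end{proof}

We shall also use the following smoothing. Take a partition of unity $\zeta_l$ subordinate to coordinate charts and standard mollifiers $\varrho_j$ at scale $1/j$. Put $\mathsf M_jh=\sum_l(\zeta_lh)*\varrho_j$. Suppose $\psi\in W^{4,q}$ for all $q<\infty$ and $\omega_\psi>0$. Then $\psi_j=\mathsf M_j\psi$ lies in $\cH$ for large $j$, it converges to $\psi$ in every $W^{4,q}$, and
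\begin{equation}\label{moll}
R_{\psi_j}-\mathsf M_jR_\psi\to0\quad\text{uniformly.}
\end{equation}
Indeed, $R_\psi$ is the sum of $-g^{i\bar l}g^{p\bar r}\partial_i\partial_{\bar l}\partial_p\partial_{\bar r}\psi$ and a continuous function of the $3$-jet of $\psi$. Since $\psi\in C^3$, the leading coefficients for $\psi_j$ at $x$ and for $\psi$ at $x'$ differ by $O(1/j)$ when $|x-x'|\le1/j$. The resulting commutator is at most $Cj^{-1+2n/q}\|\psi\|_{W^{4,q}}$, and all the other terms converge uniformly.

\begin{prop}\label{euler}
Let $u\in\cH$, $\tau>0$ and $\psi=P_\tau u$. Then $\psi\in W^{4,q}$ for all $q<\infty$, $\omega_\psi>0$, and
\begin{equation}\label{EL}
R_\psi-\uR=-\frac{v(\psi,u)}\tau\qquad\text{almost everywhere.}
\end{equation}
\end{prop}

\begin{proof}
We construct a solution of \eqref{EL} and then identify it with $P_\tau u$. In this proof constants may depend on $u$ and $\tau$.

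\emph{Step 1: a fixed point problem.} Fix $\lambda>0$ with $\chi=\Ric(\omega)+\lambda\omega>0$, and let
\[
\cS=\{\psi\in C^{3,1/2}(M):\ \omega_\psi>0,\ E(\psi)=E(u)\}.
\]
We identify $\cS$ with an open subset of $C^{3,1/2}/\mathbb R$. Consider the map
\[
\cS\to C^{1,1/2}/\mathbb R,\qquad\psi\mapsto G=F_\psi-\lambda\psi .
\]
It is injective by the maximum principle, and its linearization $\Delta_\psi-\lambda$ is invertible. So it is a homeomorphism onto an open set $\mathcal U$, and $0\in\mathcal U$.

For $G\in\mathcal U$ corresponding to $\psi$, define $T(G)$ modulo constants by
\[
\Delta_\psi T(G)=\tr_\psi\chi-\uchi+v(\psi,u)/\tau .
\]
The right side is bounded, and it has mean zero by Theorem \ref{A}(2). By Lemma \ref{velocity} and linear $L^q$ theory, $T$ is continuous from $\mathcal U$ to $W^{2,q}/\mathbb R$ for every $q<\infty$. Hence $T:\mathcal U\to C^{1,1/2}/\mathbb R$ is continuous and locally compact.

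Suppose $G=\sigma T(G)$ with $0\le\sigma\le1$. Then $F_\psi\in W^{2,q}$, and differentiating the Monge--Amp\`ere equation gives $\psi\in W^{4,q}$, for all $q<\infty$. Since $\Delta_\psi G=\tr_\psi\chi-\uchi-(R_\psi-\uR)$, the equation becomes
\begin{equation}\label{path}
R_\psi-\uR=(1-\sigma)(\tr_\psi\chi-\uchi)-\sigma v/\tau,\qquad v=v(\psi,u).
\end{equation}

\emph{Step 2: estimates independent of $\sigma$.} Apply Theorem \ref{B}, with the form $(1-\sigma)\chi$, to $\psi_j=\mathsf M_j\psi$ and $u$, and let $j\to\infty$. By Lemma \ref{velocity}, \eqref{path} and Theorem \ref{A}(2),
\[
\big(\Ma+(1-\sigma)J_\chi\big)(\psi)+\sigma\,d(\psi,u)^2/\tau\le C .
\]
Now $\Ma+(1-\sigma)J_\chi=\Ent-\sigma J_{\Ric(\omega)}+(1-\sigma)\lambda J_\omega$. Therefore
\[
\Ent(\psi)\le C+\sigma\big(Cd(\psi,u)-d(\psi,u)^2/\tau\big)\le C .
\]
By Jensen's inequality and \eqref{alpha}, $\int(\sup\psi-\psi)\,d\mu_\psi\le C$. Since $E(\psi)=E(u)$, this bounds $|\sup\psi|$. In particular $v\ge\inf(u-\psi)\ge-C$.

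By \eqref{moll} and \eqref{path} we have $\Delta_{\psi_j}F_{\psi_j}=-h_j+\tr_{\psi_j}\eta$, where
\[
\eta=\Ric(\omega)-(1-\sigma)\chi,\qquad h_j=\uR-(1-\sigma)\uchi-\sigma\,\mathsf M_jv/\tau+o(1)
\]
and the error is uniform on $M$. For large $j$ we have $h_j\le C$, so Lemma \ref{oneside} bounds $\osc\psi_j$. Thus $|\psi|\le C$. It follows that $|v|\le C$, and so $|h_j|\le C$ for large $j$. Theorem \ref{E} now applies to $\psi_j$ for every $p>n$. With the Schauder estimates it gives, in the limit,
\[
C^{-1}\omega\le\omega_\psi\le C\omega,\qquad\|\psi\|_{C^{3,3/4}}\le C .
\]

\emph{Step 3: existence.} By Step 2, the solutions of $G=\sigma T(G)$, $0\le\sigma\le1$, form a compact subset of $\mathcal U$. It contains $0$. Cover it by finitely many open balls whose closures lie in $\mathcal U$ and have relatively compact image under $T$, and let $\Omega$ be their union. The Leray--Schauder degree of $I-\sigma T$ on $\Omega$ is independent of $\sigma$, so it equals $1$. Hence there is a solution for $\sigma=1$, that is, a solution $\psi$ of \eqref{EL}.

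\emph{Step 4: identification.} Let $w\in\cH$. Apply Theorems \ref{B} and \ref{A}(4) at $\psi_j$ and pass to the limit. With $\ell=\int v(\psi,u)v(\psi,w)\,d\mu_\psi$ we get
\[
\Ma(w)\ge\Ma(\psi)+\frac\ell\tau,\qquad\frac{d(w,u)^2}{2\tau}\ge\frac{d(\psi,u)^2}{2\tau}-\frac\ell\tau .
\]
Add these inequalities. By the approximation statement in Theorem \ref{B}, the sum holds for all $w\in\cE^2$. So $\psi=P_\tau u$.
\end{proof}

\begin{prop}\label{step}
If $u\in\cE^2$ and $0<\tau<1/\Lambda$, then $N(P_\tau u)\le(1-\Lambda\tau)^{-1}N(u)$.
\end{prop}

\begin{proof}
First let $u\in\cH$, $\psi=P_\tau u$ and $\psi_j=\mathsf M_j\psi$. By \eqref{EL} and Lemma \ref{velocity},
\[
v(\psi_j,u)+\tau(R_{\psi_j}-\uR)\to0\quad\text{in }L^2 .
\]
The $\psi_j$ converge in every $W^{4,q}$, so the functions $(1+a)\Delta\rho-k\rho$ which represent $dN_{\psi_j}$ in \eqref{dN} are bounded in $L^2$. Propositions \ref{convex} and \ref{key} give
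\[
N(u)\ge N(\psi_j)-\tau\,dN_{\psi_j}(R_{\psi_j}-\uR)-o(1)\ge(1-\Lambda\tau)N(\psi_j)-o(1).
\]
This proves the claim for $u\in\cH$. The general case follows from Lemma \ref{basic}(3), (4) and the continuity of $P_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
For $m>\Lambda t$, Proposition \ref{step} gives
\[
N\big((P_{t/m})^m\varphi(0)\big)\le(1-\Lambda t/m)^{-m}N(\varphi(0)).
\]
Let $m\to\infty$ and use lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{geom}]
The smooth flow is part of a weak flow, which is $d$-continuous on $[0,T]$. For each $a<1/(n+1)$ it stays in some $\cB_A$, by Theorem \ref{apriori}. Lemma \ref{basic} gives the density bound, a uniform H\"older bound, and uniform convergence as $t\to T$. Hence $\varphi(t)$ converges in any smaller H\"older exponent. For K\"ahler metrics in a fixed class, an $L^q$ bound on the density with $q>1$ implies the stated diameter and volume bounds \cite{GPSS,GT}.
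\end{proof}

\section{Smoothness at almost every time}

Equation \eqref{EL} suggests that $d_p(u,P_\tau u)/\tau$ can replace the $L^p$ norm of the scalar curvature when $u$ is not known to be smooth.

\begin{prop}\label{crit}
Let $N(u)<\infty$ and $p>n$. Suppose that $d_p(u,P_{\tau_i}u)\le A\tau_i$ for a sequence $\tau_i\to0$. Then $u\in C^{2,\kappa}$ for some $\kappa>0$, and $\omega_u>0$.
\end{prop}

\begin{proof}
Take $u_j\in\cH$ as in Lemma \ref{basic}(4), and fix $\tau=\tau_i\le1/(2\Lambda)$. Then $P_\tau u_j\to P_\tau u$ in $\cE^2$, and $N(P_\tau u_j)\le2N(u_j)$ by Proposition \ref{step}. By Lemma \ref{basic}(2) the convergence is uniform, so it also holds for $d_p$. By \eqref{EL} and Theorem \ref{A}(2), the potential $\psi=P_\tau u_j$ satisfies
\[
\|R_\psi-\uR\|_{L^p(\mu_\psi)}=d_p(u_j,P_\tau u_j)/\tau\le A+1
\]
for large $j$. Smoothing $\psi$ and taking a diagonal sequence, we obtain $w_i\in\cH$ with $d(w_i,u)\to0$ and with $N(w_i)$ and $\|R_{w_i}\|_{L^p(\mu_{w_i})}$ bounded. By Lemma \ref{basic}, $w_i\to u$ uniformly and $\Ent(w_i)$ is bounded. Apply Theorem \ref{E} with $h=R_{w_i}$ and $\eta=\Ric(\omega)$, and let $i\to\infty$.
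\end{proof}

From now on $\varphi(t)$ is a weak Calabi flow with $N(\varphi(0))<\infty$. The next lemma uses only convexity and nonpositive curvature.

\begin{lem}\label{second}
Let $t,\tau>0$ and $u=\varphi(t)$. Let $m_\tau$ be the midpoint of $u$ and $P_\tau u$. Then
\[
d(m_\tau,P_{\tau/2}u)\le\frac\tau2\big(\Ca(t)-\Ca(t+\tau)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Put $\delta=\Ca(t)-\Ca(t+\tau)$ and
\[
\Phi_\tau(w)=\Ma(w)-\Ma(u)+\frac{d(u,w)^2}{2\tau}+\frac\tau2\Ca(t).
\]
This functional is minimized by $P_\tau u$. It is nonnegative, because $\Ma(w)-\Ma(u)\ge-\Ca(t)^{1/2}d(u,w)$. By Theorem \ref{C} and the Cauchy--Schwarz inequality,
\[
\Phi_\tau(P_\tau u)\le\Phi_\tau(\varphi(t+\tau))\le\frac12\int_t^{t+\tau}\big(\Ca(t)-\Ca(s)\big)\,ds\le\frac{\tau\delta}2 .
\]
The convexity of $\Ma$ gives
\[
\Phi_{\tau/2}(m_\tau)\le\frac12\Phi_\tau(P_\tau u)\le\frac{\tau\delta}4 .
\]
Since $\cE^2$ is CAT(0), $\Phi_{\tau/2}$ is $(2/\tau)$-convex. Comparing with its minimum, which is nonnegative, we get $\Phi_{\tau/2}(m_\tau)\ge d(m_\tau,P_{\tau/2}u)^2/\tau$.
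\end{proof}

\begin{theo}\label{regular}
Let $n\ge2$, $\gamma>(n-2)/2$ and $t>0$. Suppose that
\begin{equation}\label{holder}
\Ca(t)-\Ca(t+\tau)=O(\tau^\gamma)\qquad\text{as }\tau\downarrow0 .
\end{equation}
Then $\varphi(t)\in C^{2,\kappa}$ for some $\kappa>0$, $\omega_{\varphi(t)}>0$, and all times in some interval $(t,t+\epsilon)$ are regular.
\end{theo}

\begin{proof}
Consider the number
\[
\nu=\Big(1+\frac\gamma2\Big)\frac{2+\alpha(p-2)}p .
\]
At $p=n$ and $\alpha=\frac2{n+2}$ it equals $\frac{4+2\gamma}{n+2}$, which is greater than $1$. So we can fix $p>n$ and $0<\alpha<\frac2{n+2}$ with $\nu>1$.

Let $u=\varphi(t)$. By Theorem \ref{apriori}, $N(u)<\infty$. By Propositions \ref{step} and \ref{convex}, there are $\tau_0,A>0$ such that $u$, $P_\tau u$ and $m_\tau$ lie in $\cB_A$ for all $\tau\le\tau_0$. We use in turn \eqref{darvas}, Lemma \ref{basic}(2), and Lemma \ref{second} with \eqref{holder}:
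\begin{align*}
d_p(m_\tau,P_{\tau/2}u)^p&\le C\,\|m_\tau-P_{\tau/2}u\|_{L^\infty}^{p-2}\;d(m_\tau,P_{\tau/2}u)^2\\
&\le C\,d(m_\tau,P_{\tau/2}u)^{2+\alpha(p-2)}\le C\tau^{p\nu}.
\end{align*}
The weak geodesic from $u$ to $P_\tau u$ has constant speed for $d_p$ as well as for $d$. So $d_p(u,m_\tau)=\frac12d_p(u,P_\tau u)$, and the triangle inequality gives
\[
\frac{d_p(u,P_{\tau/2}u)}{\tau/2}\le\frac{d_p(u,P_\tau u)}\tau+C\tau^{\nu-1}.
\]
The quotient at $\tau_0$ is finite, since both potentials are bounded. The errors are summable over $\tau_i=2^{-i}\tau_0$. Hence $d_p(u,P_{\tau_i}u)\le C\tau_i$, and Proposition \ref{crit} shows that $u\in C^{2,\kappa}$ and $\omega_u>0$.

Let $\tilde\varphi(s)$, $0<s<\epsilon$, be the smooth solution issuing from $u$ given by Theorem \ref{F}. For $0<s'<s$, Theorem \ref{C} gives
\[
d(\tilde\varphi(s),\varphi(t+s))\le d(\tilde\varphi(s'),\varphi(t+s')).
\]
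The right side tends to $0$ with $s'$. So $\varphi(t+s)=\tilde\varphi(s)$.
\end{proof}

The threshold $(n-2)/2$ is the one that scaling predicts. When lengths are multiplied by $r$, time is multiplied by $r^4$ and $\int R^2\omega_\varphi^n$ by $r^{2n-4}$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $0<a<\min\{\frac14,q-1\}$. Then $N(\varphi_0)<\infty$ by Theorem \ref{D}. Fix $\gamma>\frac12$, and let $\Sigma_\gamma$ be the set of $t>0$ at which \eqref{holder} fails.

We claim that $\Sigma_\gamma$ has zero $\gamma$-dimensional Hausdorff measure. Fix $t_0,r,L>0$. Every $t\in\Sigma_\gamma\cap[t_0,\infty)$ is the left endpoint of an interval $[t,t+\tau]$ with $\tau<r$ and
\[
L\tau^\gamma\le\Ca(t)-\Ca(t+\tau).
\]
By Vitali's lemma there is a disjoint subfamily of these intervals, of lengths $\tau_i$, whose fivefold enlargements cover $\Sigma_\gamma\cap[t_0,\infty)$. Since $\Ca$ is nonnegative and non-increasing, $\sum_i(5\tau_i)^\gamma\le5^\gamma\Ca(t_0)/L$. Letting $r\to0$ and $L\to\infty$ proves the claim.

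By Theorem \ref{regular}, every point of $\Sigma\setminus\Sigma_\gamma$ is the left endpoint of a component of $(0,\infty)\setminus\Sigma$. There are only countably many such points. So $\Sigma$ has zero $\gamma$-dimensional measure for every $\gamma>\frac12$, and its dimension is at most $\frac12$.

In particular the weak flow has the properties listed in the second part of the theorem. Let $\tilde\varphi$ be another curve with these properties. The function $d(\varphi(t),\tilde\varphi(t))$ is locally Lipschitz for $t>0$. By Theorem \ref{C}, it is non-increasing on each interval where $\tilde\varphi$ is a smooth solution. These intervals have full measure, so the function is non-increasing on $(0,\infty)$. It tends to $0$ as $t\to0$, so $\tilde\varphi=\varphi$.
\end{proof}

\section{Further questions}

\begin{q}
Can $\Sigma$ be nonempty on a threefold? If so, does it have zero $\frac12$-dimensional Hausdorff measure?
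\end{q}

Our argument loses an arbitrarily small power both in Lemma \ref{cap} and in Theorem \ref{E}, so it does not reach this endpoint.

\begin{q}
Is the weak flow from smooth data smooth at almost every time when $n=4$?
\end{q}

A monotone function satisfies \eqref{holder} with $\gamma=1$ almost everywhere, while Theorem \ref{regular} needs $\gamma>1$ in this dimension. So $n=4$ is exactly the borderline case.

\begin{q}
Is there a local version of Theorem \ref{regular}? Scaling suggests that the singular set in $M\times(0,\infty)$ has parabolic dimension at most $2n-4$ with respect to the evolving metric.
\end{q}

\end{document}
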